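\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Prob}[The]{Problem}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\NS}{\mathrm{NS}_{\R}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\begin{center}
{\Large\bf Volume and Projectivity: Kodaira's Theorem in Bidegree $(n-1,\,n-1)$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We prove that a compact K\"ahler manifold is projective if its dual K\"ahler cone has a rational interior point. This solves the Oguiso--Peternell problem in every dimension. Equivalently, every non-projective compact K\"ahler manifold carries a non-zero nef class orthogonal to all Hodge classes of bidimension $(1,\,1)$. The proof uses linear flows on $H^{1,\,1}$, built from derivations of the cohomology ring, which preserve the K\"ahler cone and do not decrease the volume of any subvariety. These flows also show that, on a projective manifold, the volume of a $(1,\,1)$-class is at most the volume of its algebraic part. We deduce that a manifold of class ${\cal C}$ is Moishezon if and only if it carries a balanced metric with rational class, and that a compact K\"ahler manifold containing a proper positive-dimensional submanifold with ample normal bundle is projective.}

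\section{Introduction}

Let $X$ be a compact K\"ahler manifold with $\dim_{\C}X=n\geq 2$. All manifolds will be connected. We write $\K\subset H^{1,\,1}(X,\,\R)$ for the K\"ahler cone. Its closure $\overline{\K}$ is the {\bf nef} cone, and its dual
$$\K^{\vee}=\{\gamma\in H^{n-1,\,n-1}(X,\,\R)\ :\ \gamma.\alpha\geq 0\ \mbox{ for all }\alpha\in\K\}$$
is the {\bf dual K\"ahler cone}. The interior of $\K^{\vee}$ consists of the classes that are positive on every non-zero nef class. It contains the balanced and the Gauduchon cones of $X$.

The estimates for the volume of a difference of nef classes in [Pop15] belong to a programme, begun in [DP04] and [BDPP13], whose goal is to make positivity in bidegree $(n-1,\,n-1)$ available for the classification of K\"ahler manifolds. The inequality $\Vol(\alpha-\beta)\geq\alpha^n-n\,\alpha^{n-1}.\beta$ sought in [Pop15] has since been proved by Witt Nystr\"om [WN19] on projective manifolds and by Tosatti [Tos26] on all compact K\"ahler manifolds. (See [LMMQ26] for its strong form.) As a result, the movable cone and the closures of the balanced and the Gauduchon cones coincide on a K\"ahler manifold, and they are dual to the pseudo-effective cone.

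This identifies the cones, but leaves open a basic classification question about them. In bidegree $(1,\,1)$, a positive rational class makes $X$ projective, by Kodaira's theorem. Is the same true on the dual side?

\begin{Prob}(Oguiso--Peternell [OP00], [OP04])\label{Prob:OP} Suppose that the interior of $\K^{\vee}$ contains a class of $H^{2n-2}(X,\,\Q)$. How algebraic is $X$? Is it projective?
\end{Prob}

The question grew out of Huybrechts's work on hyperk\"ahler manifolds. It was answered for surfaces in [OP00] and studied for threefolds in [OP04]. Lin [Lin20] proved that the Albanese torus of such an $X$ is projective and settled the Ricci-flat case. He also obtained results on threefolds, including projectivity when the rational class is interior to the smaller cone dual to the pseudo-effective cone. To our knowledge, Problem \ref{Prob:OP} has remained open even for $n=3$. The difficulty is that a rational class of bidegree $(n-1,\,n-1)$ comes with no line bundle. Nor can it be moved to degree $2$ by the hard Lefschetz theorem, since that would require a rational K\"ahler class.

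We solve the problem in all dimensions. By a {\it Hodge class} we mean an element of some $H^{2k}(X,\,\Q)\cap H^{k,\,k}(X,\,\C)$. Let $\NS$ be the real span of the Hodge classes of degree $2$, and let
$$\T=\T(X):=\{x\in H^2(X,\,\R)\ :\ x.\gamma=0\ \mbox{ for every Hodge class }\gamma\mbox{ of degree }2n-2\}$$
be the {\bf transcendental part} of $H^2(X,\,\R)$.

\begin{The}\label{The:main} For a compact K\"ahler manifold $X$, the following are equivalent.

$(i)$\, $X$ is projective.

$(ii)$\, The interior of $\K^{\vee}$ contains a rational class.

$(iii)$\, $\T$ contains no non-zero nef class.
\end{The}

In particular, every non-projective compact K\"ahler manifold has a non-zero nef class whose degree on every curve is zero.

When $X$ is projective, $H^2(X,\,\R)=\NS\oplus\T$. We call the component $\alpha_{\alg}\in\NS$ of a class $\alpha$ its {\bf algebraic part}. The proof of Theorem \ref{The:main} also yields a comparison of volumes, where $\Vol$ is the volume of [Bou02].

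\begin{The}\label{The:volume} Let $X$ be projective and let $\alpha\in H^{1,\,1}(X,\,\R)$. Then $\Vol(\alpha_{\alg})\geq\Vol(\alpha)$. If $\alpha$ is K\"ahler, then so is $\alpha_{\alg}$, and $\alpha_{\alg}^p.Y\geq\alpha^p.Y$ for every $p$-dimensional subvariety $Y\subset X$.
\end{The}

We give two applications to manifolds of {\it class} ${\cal C}$, i.e. those that admit a K\"ahler modification. They satisfy the $\partial\bar\partial$-lemma, so their Bott-Chern and Aeppli cohomology groups embed canonically in de Rham cohomology. The first application is a Kodaira-type theorem for the balanced and Gauduchon cones discussed in [Pop15, \S 6].

\begin{The}\label{The:balanced} For a compact $n$-dimensional manifold $X$ of class ${\cal C}$, the following are equivalent.

$(i)$\, $X$ is Moishezon.

$(ii)$\, There is a balanced metric $\omega$ on $X$ such that the class of $\omega^{n-1}$ is rational.

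$(iii)$\, There is a Gauduchon metric $\omega$ on $X$ such that the Aeppli class of $\omega^{n-1}$ is rational.
\end{The}

For the second application, let $\Proj(N)$ denote the bundle of lines of a vector bundle $N$. We say that $N^{\star}$ is {\it pseudo-effective (psef)} if ${\cal O}_{\Proj(N)}(1)$ is psef.

\begin{The}\label{The:normal} Let $X$ be a compact manifold of class ${\cal C}$ and let $Y\subset X$ be a closed submanifold with $0<\dim Y<n$ and normal bundle $N$. Suppose that either

$(a)$\, $Y$ is Moishezon and $N^{\star}$ is not psef; or

$(b)$\, $N$ is ample.

\noindent Then $X$ is Moishezon. In particular, if $X$ is K\"ahler, it is projective.
\end{The}

The case of a curve with ample normal bundle in a K\"ahler threefold is a question of [OP04], also studied in [Lin20]. Note that $Y$ is not assumed to deform in $X$.

\vspace{1ex}

Two ingredients will be used throughout. Let ${\cal P}$ be the set of classes $\alpha\in H^{1,\,1}(X,\,\R)$ such that $\alpha^p.Y>0$ for every irreducible analytic subset $Y\subset X$, where $p=\dim Y\geq 1$.

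\begin{The}([DP04, Theorem 0.1])\label{The:DP} The K\"ahler cone $\K$ is a connected component of ${\cal P}$.
\end{The}

Applying this to the path $\alpha+t\{\omega\}$, with $t\geq 0$ and $\omega$ K\"ahler, we see that
\begin{equation}\label{eqn:nefP}\overline{\K}\cap{\cal P}=\K.\end{equation}
The second ingredient is the Hovanskii-Teissier inequalities [Dem93, Proposition 5.2]. On a K\"ahler desingularisation of $Y$, they give
\begin{equation}\label{eqn:concave}\alpha\longmapsto(\alpha^p.Y)^{1/p}\quad\mbox{is concave on }\K.\end{equation}

To prove Theorem \ref{The:main}, we maximise the volume on a compact set of K\"ahler classes and show that some maximiser is annihilated by a Lie algebra $\g$ whose invariants are algebraic. Several elements of this plan have precedents. The algebra $\g$ is a convenient substitute for the Lie algebra of the Hodge (special Mumford-Tate) group. Theorem \ref{The:DP} is used in [DP04] to transport K\"ahler cones in families, much as in our Lemma \ref{Lem:zero}. Optimising the volume against a fixed curve class is the idea behind the Zariski decomposition of Lehmann and Xiao [LX16]. The step for which we know no earlier source is Proposition \ref{Prop:flow}. The elements of $\g$ that do {\it not} preserve $H^{1,\,1}$ give rise, at second order, to flows on $H^{1,\,1}$ along which the volumes of all subvarieties are monotone.

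Our proofs do not use the transcendental Morse inequalities. We make no claim on these inequalities outside class ${\cal C}$, nor on the conjecture on $\partial\bar\partial$-manifolds in [Pop15, \S 6].

\section{Derivations of the cohomology ring}\label{section:derivations}

In \S\S\ref{section:derivations}--\ref{section:proofs}, $X$ is a compact K\"ahler manifold.

\begin{Def} Let $\g$ be the Lie algebra over $\Q$ of all degree-preserving linear maps $g$ from $H^{\bullet}(X,\,\Q)$ to itself such that
$$g(xy)=g(x)\,y+x\,g(y)\ \mbox{ for all }x,y,\qquad\mbox{and}\qquad g(\gamma)=0\ \mbox{ for every Hodge class }\gamma.$$
\end{Def}

These are linear conditions with rational coefficients. Hence $\g_{\R}:=\g\otimes\R$ and $\g_{\C}:=\g\otimes\C$ consist of {\it all} the real, resp. complex, degree-preserving derivations that annihilate the Hodge classes. For $j\in\mathbb{Z}$, let $\g^j$ be the space of $g\in\g_{\C}$ that map $H^{p,\,q}$ into $H^{p+j,\,q-j}$ for all $p,q$. Complex conjugation exchanges $\g^j$ and $\g^{-j}$.

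\begin{Lem}\label{Lem:g} $(i)$\, $\g_{\C}=\bigoplus_j\g^j$.

$(ii)$\, If $g\in\g_{\C}$, if $\gamma$ is a Hodge class of degree $2n-2p$ and if $x\in H^{2p}(X,\,\C)$, then $g(x).\gamma=0$. In particular, $g$ maps $H^2(X,\,\C)$ into $\T\otimes\C$.

$(iii)$\, A class of $H^2(X,\,\R)$ that is annihilated by $\g$ lies in $\NS$.
\end{Lem}

\noindent{\it Proof.} Let $W$ act on $H^{p,\,q}$ as multiplication by $i(p-q)$. This is a real derivation that annihilates all classes of type $(k,\,k)$, so $W\in\g_{\R}$.

$(i)$\, The operator $[W,\,\cdot\,]$ is diagonalisable on the degree-preserving endomorphisms of $H^{\bullet}(X,\,\C)$. Its eigenspace for the eigenvalue $2ij$ consists of the maps that shift types by $(j,\,-j)$. The subspace $\g_{\C}$ is stable under this operator, so it is the sum of its intersections with the eigenspaces.

$(ii)$\, The group $H^{2n}(X,\,\C)$ is spanned by a Hodge class, so $g$ vanishes on it. Thus $0=g(x\gamma)=g(x)\,\gamma+x\,g(\gamma)=g(x)\,\gamma$.

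$(iii)$\, The common kernel of $\g$ in $H^2(X,\,\R)$ is defined by rational linear equations, so it is spanned by rational classes. Each of these is annihilated by $\g_{\R}$, hence by $W$. It is therefore of type $(1,\,1)$. \hfill$\Box$

\vspace{2ex}

Part $(ii)$ applies to the class of any subvariety $Y\subset X$. This is what links $\g$ to the K\"ahler cone.

\begin{Lem}\label{Lem:zero} Let $g\in\g^0$ be real and let $\alpha\in\K$. For every $t\in\R$, the class $\alpha_t:=e^{tg}\alpha$ is K\"ahler and lies in $\alpha+\T$. Moreover, $\alpha_t^p.Y=\alpha^p.Y$ for every $p$-dimensional subvariety $Y$.
\end{Lem}

\noindent{\it Proof.} The path $\alpha_t$ stays in $H^{1,\,1}(X,\,\R)$. By Lemma \ref{Lem:g}$(ii)$, its velocity $g\alpha_t$ lies in $\T$ and
$$\frac{d}{dt}\,(\alpha_t^p.Y)=g(\alpha_t^p).Y=0.$$
So the path stays in ${\cal P}$. By Theorem \ref{The:DP}, it stays in $\K$. \hfill$\Box$

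\section{Monotonicity of intersection numbers}\label{section:flow}

Fix $g\in\g^1$. If $\alpha\in H^{1,\,1}(X,\,\R)$, then $g\alpha$ is the class of a unique holomorphic $2$-form $\sigma_{\alpha}$, while $\bar g\alpha$ is the class of $\bar\sigma_{\alpha}$. The classes $\bar g g\alpha$ and $g\bar g\alpha$ are of type $(1,\,1)$ and are conjugate to each other. We can therefore define a real linear map
\begin{equation}\label{eqn:L}L_g:=-\frac{1}{2}\,(\bar g g+g\bar g)\ :\ H^{1,\,1}(X,\,\R)\longrightarrow H^{1,\,1}(X,\,\R).\end{equation}
Its image lies in $\T$ by Lemma \ref{Lem:g}$(ii)$.

For example, on a K3 surface with holomorphic $2$-form $\sigma$, every real $(1,\,1)$-class $v\in\T$ defines an element of $\g^1$ that acts on $H^2$ by $g(x)=(x.v)\,\sigma-(x.\sigma)\,v$. In this case, $L_g\alpha=(\sigma.\bar\sigma)\,(\alpha.v)\,v$.

\begin{Lem}\label{Lem:identity} Let $\omega$ be a K\"ahler metric with class $\alpha$ and let $Y\subset X$ be a subvariety of dimension $p\geq 1$. Then
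\begin{equation}\label{eqn:identity}p\ \alpha^{p-1}.(L_g\alpha).Y=\int_{Y_{reg}}\big|(\sigma_{\alpha})_{|Y}\big|^2_{\omega}\ \omega^p\geq 0.\end{equation}
\end{Lem}

\noindent{\it Proof.} If $p=1$, both sides vanish, since $L_g\alpha\in\T$ and a curve has no non-zero $(2,\,0)$-forms. Let $p\geq 2$. We apply Lemma \ref{Lem:g}$(ii)$ to the derivation $\bar g$, to the class $x=\alpha^{p-1}\,g\alpha$ and to the class of $Y$. The Leibniz rule gives
$$0=(p-1)\ \alpha^{p-2}.(\bar g\alpha).(g\alpha).Y+\alpha^{p-1}.(\bar g g\alpha).Y.$$
Taking real parts, we get
$$\alpha^{p-1}.(L_g\alpha).Y=(p-1)\int_{Y_{reg}}\sigma_{\alpha}\wedge\bar\sigma_{\alpha}\wedge\omega^{p-2}.$$
At a regular point of $Y$, choose coordinates on $Y$ in which $\omega_{|Y}=\sum_j i\,dz_j\wedge d\bar z_j$, and write $(\sigma_{\alpha})_{|Y}=\sum_{j<k}\sigma_{jk}\,dz_j\wedge dz_k$. We have
$$dz_j\wedge dz_k\wedge d\bar z_j\wedge d\bar z_k=(i\,dz_j\wedge d\bar z_j)\wedge(i\,dz_k\wedge d\bar z_k).$$
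Hence, at that point of $Y$,
$$p(p-1)\ \sigma_{\alpha}\wedge\bar\sigma_{\alpha}\wedge\omega^{p-2}=\Big(\sum_{j<k}|\sigma_{jk}|^2\Big)\,\omega^p.$$
This proves (\ref{eqn:identity}), the squared norm being $\sum_{j<k}|\sigma_{jk}|^2$. \hfill$\Box$

\begin{Prop}\label{Prop:flow} Let $g\in\g^1$ and $\alpha\in\K$. Put $\alpha_t:=e^{tL_g}\alpha$ for $t\geq 0$.

$(i)$\, For every $t\geq 0$, the class $\alpha_t$ is K\"ahler and lies in $\alpha+\T$.

$(ii)$\, For every $p$-dimensional subvariety $Y$, the function $t\mapsto\alpha_t^p.Y$ is non-decreasing.

$(iii)$\, If $g\alpha\neq 0$, then $\frac{d}{dt}\big|_{t=0}\,\alpha_t^n>0$.
\end{Prop}

\noindent{\it Proof.} The velocity $L_g\alpha_t$ lies in $\T$, so $\alpha_t\in\alpha+\T$. Since $\K$ is open, there is a largest $t_0\in(0,\,+\infty]$ such that $\alpha_t\in\K$ for all $t\in[0,\,t_0)$. On this interval, Lemma \ref{Lem:identity} gives
$$\frac{d}{dt}\,(\alpha_t^p.Y)=p\ \alpha_t^{p-1}.(L_g\alpha_t).Y\geq 0\qquad\mbox{for every }Y.$$
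Suppose that $t_0$ is finite. Then $\alpha_{t_0}$ is nef and $\alpha_{t_0}^p.Y\geq\alpha^p.Y>0$ for every $Y$. By (\ref{eqn:nefP}), the class $\alpha_{t_0}$ is K\"ahler. As $\K$ is open, this contradicts the maximality of $t_0$. Thus $t_0=+\infty$, which proves $(i)$ and $(ii)$. Part $(iii)$ is (\ref{eqn:identity}) for $Y=X$. \hfill$\Box$

\section{Projectivity and the volume of the algebraic part}\label{section:proofs}

Theorems \ref{The:main} and \ref{The:volume} both follow from the next statement.

\begin{Prop}\label{Prop:max} Suppose that $\T\cap\overline{\K}=\{0\}$. For every K\"ahler class $\alpha$, there is a K\"ahler class $\beta\in\NS$ such that $\beta-\alpha\in\T$ and $\beta^p.Y\geq\alpha^p.Y$ for every $p$-dimensional subvariety $Y\subset X$.
\end{Prop}

\noindent{\it Proof.} Consider the set
$${\cal A}:=\{\theta\in\K\cap(\alpha+\T)\ :\ \theta^{\dim Y}.Y\geq\alpha^{\dim Y}.Y\ \mbox{ for every subvariety }Y\subset X\}.$$

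\noindent{\it Step 1: ${\cal A}$ is non-empty, convex and compact.} It contains $\alpha$ and is convex by (\ref{eqn:concave}). A limit of elements of ${\cal A}$ is nef and satisfies the same inequalities, so it is K\"ahler by (\ref{eqn:nefP}). Thus ${\cal A}$ is closed. If it contained a sequence $\theta_k$ with $\|\theta_k\|\to+\infty$, any limit point of $\theta_k/\|\theta_k\|$ would be a non-zero nef class in $\T$. This is excluded, so ${\cal A}$ is bounded.

Let ${\cal M}\subset{\cal A}$ be the set on which $\theta\mapsto\theta^n$ attains its maximum. It is non-empty and compact. It is also convex, by (\ref{eqn:concave}) for $Y=X$.

\vspace{1ex}

\noindent{\it Step 2: every $\theta\in{\cal M}$ is annihilated by $\g^j$ for all $j\neq 0$.} Let $g\in\g^1$. By parts $(i)$ and $(ii)$ of Proposition \ref{Prop:flow}, we have $e^{tL_g}\theta\in{\cal A}$ for all $t\geq 0$. If $g\theta\neq 0$, part $(iii)$ contradicts the maximality of $\theta^n$. Hence $\g^1\theta=0$. Since $\theta$ is real, conjugation gives $\g^{-1}\theta=0$. If $|j|\geq 2$, then $\g^j\theta\subset H^{1+j,\,1-j}=0$.

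\vspace{1ex}

\noindent{\it Step 3: some $\beta\in{\cal M}$ is also annihilated by $\g^0$.} Let $\beta\in{\cal M}$ be the barycentre of ${\cal M}$ for the Lebesgue measure of its affine hull. It is fixed by every linear automorphism of $H^{1,\,1}(X,\,\R)$ that maps ${\cal M}$ onto itself. If $g\in\g^0$ is real, Lemma \ref{Lem:zero} shows that the maps $e^{tg}$, for $t\in\R$, preserve both ${\cal A}$ and the function $\theta\mapsto\theta^n$. They therefore map ${\cal M}$ onto itself. So $e^{tg}\beta=\beta$ for all $t$, and $g\beta=0$. The space $\g^0$ is stable under conjugation, hence spanned by its real elements. Thus $\g^0\beta=0$.

\vspace{1ex}

By Steps 2 and 3 and Lemma \ref{Lem:g}$(i)$, the class $\beta$ is annihilated by $\g_{\C}$. Lemma \ref{Lem:g}$(iii)$ gives $\beta\in\NS$. The other properties of $\beta$ hold because $\beta\in{\cal A}$. \hfill$\Box$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:main}.} $(i)\Rightarrow(ii)$. Let $\omega$ be a K\"ahler metric with rational class. A non-zero nef class contains a non-zero closed positive current, so it has positive intersection with $\{\omega\}^{n-1}$. Thus $\{\omega\}^{n-1}$ is a rational interior point of $\K^{\vee}$.

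$(ii)\Rightarrow(iii)$. A rational interior point of $\K^{\vee}$ is a Hodge class. It vanishes on $\T$ and is positive on $\overline{\K}\setminus\{0\}$.

$(iii)\Rightarrow(i)$. By Proposition \ref{Prop:max}, the open subset $\K\cap\NS$ of $\NS$ is non-empty. It therefore contains a rational class, and $X$ is projective by Kodaira's embedding theorem. \hfill$\Box$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:volume}.} We first recall why $H^2(X,\,\R)=\NS\oplus\T$. Let $h$ be an ample class. By the hard Lefschetz theorem, multiplication by $h^{n-2}$ is a bijection between the Hodge classes of degree $2$ and those of degree $2n-2$. So $\T$ is the orthogonal complement of $\NS$ for the form $(x,\,y)\mapsto x.y.h^{n-2}$. This form is non-degenerate on $\NS$ by the Hodge index theorem.

If $\alpha$ is K\"ahler, Proposition \ref{Prop:max} applies, thanks to Theorem \ref{The:main}. The class $\beta$ it provides must be $\alpha_{\alg}$. This proves the second statement.

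For the first statement we may assume that $\alpha$ is big, since otherwise $\Vol(\alpha)=0$. Let $\varepsilon>0$. By Fujita approximation [Bou02, Theorem 1.4], there are a modification $\mu:\widetilde X\to X$, a K\"ahler class $\theta$ on $\widetilde X$ and an effective $\R$-divisor $D$ such that
$$\mu^{\star}\alpha=\theta+\{D\}\qquad\mbox{and}\qquad\theta^n\geq\Vol(\alpha)-\varepsilon.$$
The manifold $\widetilde X$ is K\"ahler and Moishezon, hence projective. Both $\mu^{\star}$ and $\mu_{\star}$ preserve Hodge classes. Hence $\mu^{\star}$ maps $\NS(X)$ into $\NS(\widetilde X)$ and, by the projection formula, $\T(X)$ into $\T(\widetilde X)$. Taking algebraic parts, we get $\mu^{\star}(\alpha_{\alg})=\theta_{\alg}+\{D\}$. The K\"ahler case now gives
$$\Vol(\alpha_{\alg})=\Vol(\mu^{\star}\alpha_{\alg})\geq\theta_{\alg}^n\geq\theta^n\geq\Vol(\alpha)-\varepsilon.$$
We conclude by letting $\varepsilon\downarrow 0$. \hfill$\Box$

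\section{Applications of Monge-Amp\`ere equations}\label{section:MA}

We now turn Theorem \ref{The:main} into a criterion that can be checked at a single point. We put $dd^c=\frac{i}{\pi}\partial\bar\partial$, so that $(dd^c\log|z|)^n$ is the Dirac mass at $0\in\C^n$. The Lelong number of a current $T$ at $y$ is denoted by $\nu(T,\,y)$. The next lemma is Demailly's mass concentration [Dem93, \S 6]. We include the short proof.

\begin{Lem}\label{Lem:concentration} Let $\beta$ be a K\"ahler class on a compact K\"ahler $n$-fold $X$, let $y\in X$ and let $0<\tau<(\beta^n)^{1/n}$. Then $\beta$ contains a closed positive current $T$ with $\nu(T,\,y)\geq\tau$.
\end{Lem}

\noindent{\it Proof.} Fix a K\"ahler metric $\omega\in\beta$. Choose coordinates $z$ centred at $y$, defined near the closed unit ball $\overline B$, and write $\omega=dd^ch$ there. Let $\chi$ be a smooth convex function on $\R$ that is constant on $(-\infty,\,-1]$ and satisfies $\chi(t)=t$ for $t\geq 0$. For $0<\delta<1$, put
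$$u_{\delta}:=\chi\big(\log(|z|/\delta)\big)+\log\delta.$$
This function is smooth and plurisubharmonic, and it equals $\log|z|$ for $|z|\geq\delta$. The form $(dd^cu_{\delta})^n$ has mass $1$ and is supported in $\{|z|\leq\delta\}$. We extend it by zero to $X$. By Yau's theorem [Yau78], there is a K\"ahler metric $\omega+dd^c\varphi_{\delta}$ such that
$$(\omega+dd^c\varphi_{\delta})^n=\tau^n\,(dd^cu_{\delta})^n+\Big(1-\frac{\tau^n}{\beta^n}\Big)\,\omega^n,\qquad\sup_X\varphi_{\delta}=0.$$
On $B$ we have $(dd^c(h+\varphi_{\delta}))^n>(\tau\,dd^cu_{\delta})^n$, so $h+\varphi_{\delta}-\tau u_{\delta}$ has no interior maximum. On $\partial B$, this function is at most $\max_{\overline B}h$. Hence $\varphi_{\delta}\leq\tau u_{\delta}+C$ on $B$, with $C$ independent of $\delta$. Any $L^1$ limit $\varphi$ of the $\varphi_{\delta}$ as $\delta\to 0$ satisfies $\varphi\leq\tau\log|z|+C$. We take $T=\omega+dd^c\varphi$. \hfill$\Box$

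\begin{Prop}\label{Prop:criterion} Let $\mu:\widetilde X\to X$ be a modification of compact complex $n$-folds with $\widetilde X$ K\"ahler. Let $y\in X$ be a point near which $\mu$ is an isomorphism. Suppose that there are a Hodge class $\gamma\in H^{2n-2}(X,\,\Q)$ and a constant $C>0$ such that
\begin{equation}\label{eqn:criterion}\nu(T,\,y)\leq C\ \gamma.\{T\}\qquad\mbox{for every closed positive $(1,\,1)$-current $T$ on $X$}.\end{equation}
Then $\widetilde X$ is projective, so $X$ is Moishezon.
\end{Prop}

\noindent{\it Proof.} Let $\beta$ be a K\"ahler class on $\widetilde X$. We apply (\ref{eqn:criterion}) to the direct images of the currents given by Lemma \ref{Lem:concentration} at the point $\mu^{-1}(y)$. This yields
\begin{equation}\label{eqn:volbound}(\beta^n)^{1/n}\leq C\ (\mu^{\star}\gamma).\beta.\end{equation}
Now fix $\beta$ and let $\alpha\in\T(\widetilde X)$ be nef. Since $\mu^{\star}\gamma$ is a Hodge class, $(\mu^{\star}\gamma).\alpha=0$. Applying (\ref{eqn:volbound}) to the K\"ahler classes $\beta+s\alpha$, we get
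$$n\,s\ \alpha.\beta^{n-1}\leq(\beta+s\alpha)^n\leq C^n\,\big((\mu^{\star}\gamma).\beta\big)^n\qquad\mbox{for all }s>0.$$
Thus $\alpha.\beta^{n-1}=0$, which forces the nef class $\alpha$ to vanish. By Theorem \ref{The:main}, $\widetilde X$ is projective. \hfill$\Box$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:balanced}.} The implication $(ii)\Rightarrow(iii)$ is clear.

$(iii)\Rightarrow(i)$. Let $\gamma$ be the Hodge class that corresponds to the Aeppli class of $\omega^{n-1}$. For every closed positive $(1,\,1)$-current $T$, the number $\gamma.\{T\}=\int_XT\wedge\omega^{n-1}$ is the mass of $T$. The Lelong number at a given point is bounded by a constant multiple of the mass. So (\ref{eqn:criterion}) holds at every point, and Proposition \ref{Prop:criterion} applies.

$(i)\Rightarrow(ii)$. This is the argument of Toma [Tom10], also recalled in [Pop15, \S 6]. Let $\mu:\widetilde X\to X$ be a modification with $\widetilde X$ projective, and let $\eta$ be a K\"ahler metric on $\widetilde X$ with rational class. Let $\Omega$ be a smooth real form in the Bott-Chern class of $\mu_{\star}(\eta^{n-1})$. Its de Rham class is rational.

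Let $T\neq 0$ be a positive $\partial\bar\partial$-closed $(1,\,1)$-current on $X$. By [AB96, Theorem 5.6], there is a positive $\partial\bar\partial$-closed current $\widetilde T$ in the Aeppli class $\mu^{\star}[T]_A$ such that $\mu_{\star}\widetilde T=T$. Hence
$$\int_XT\wedge\Omega=\int_{\widetilde X}\widetilde T\wedge\eta^{n-1}>0.$$
By the Hahn-Banach theorem, the Bott-Chern class of $\Omega$ therefore meets the open cone of positive definite $(n-1,\,n-1)$-forms. A closed form in this cone is the $(n-1)^{st}$ power of a balanced metric [Mic82]. \hfill$\Box$

\section{Submanifolds with positive normal bundle}\label{section:normal}

In this section, we prove Theorem \ref{The:normal}. When the ambient manifold is projective, Ottem [Ott16] showed that a curve with ample normal bundle has its class in the interior of the cone of curves. We need a transcendental counterpart of this. The idea that a non-psef conormal bundle limits the Lelong numbers of currents is used by Ou [Ou25], following Bost, in his algebraicity criterion for foliations. We start with hypersurfaces.

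\begin{Prop}\label{Prop:divisor} Let $X$ be a compact manifold of class ${\cal C}$ and let $E\subset X$ be a smooth connected hypersurface. If $E$ is Moishezon and ${\cal O}(-E)_{|E}$ is not psef, then $X$ is Moishezon.
\end{Prop}

\noindent{\it Proof.} The pullback of ${\cal O}(-E)_{|E}$ to a projective modification of $E$ is not psef. By the duality theorem [BDPP13, Theorem 2.2], it is negative on a complete intersection of very ample divisors on some further modification. Thus there are a modification $f:E'\to E$ with $E'$ projective and K\"ahler metrics $\eta_1,\dots,\eta_{n-2}$ on $E'$ with integral classes such that
$$c:=\int_{E'}j^{\star}\{E\}\wedge\Gamma>0,\qquad\mbox{where}\quad\Gamma:=\eta_1\wedge\dots\wedge\eta_{n-2}.$$
Here $j:E'\to X$ is $f$ followed by the inclusion. (If $n=2$, take $E'=E$ and $\Gamma=1$.) The class $\gamma:=j_{\star}\{\Gamma\}$ is a Hodge class of degree $2n-2$ on $X$, and $\gamma.\{E\}=c$.

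Let $\mu:\widetilde X\to X$ be a K\"ahler modification. It is an isomorphism outside an analytic subset of $X$ of codimension at least $2$. So we can choose $y\in E$ near which both $\mu$ and $f$ are isomorphisms. Put $y':=f^{-1}(y)$. We will check (\ref{eqn:criterion}) for $\gamma$ and $y$.

Fix a Hermitian metric $\omega$ on $X$ and a K\"ahler metric $\eta\geq j^{\star}\omega$ on $E'$. The form $\Gamma$ is strictly positive of bidimension $(1,\,1)$ on $E'$. Hence there is a constant $C_1>0$ such that
\begin{equation}\label{eqn:mass}\nu(Q,\,y')\leq C_1\int_{E'}Q\wedge\Gamma\qquad\mbox{for every closed positive $(1,\,1)$-current $Q$ on $E'$}.\end{equation}

Let $T$ be a closed positive $(1,\,1)$-current on $X$. By Demailly's regularisation theorem [Dem92, Proposition 3.7], its class contains currents $T_k$ with analytic singularities such that
$$T_k\geq-\varepsilon_k\,\omega,\qquad\varepsilon_k\to 0,\qquad\nu(T_k,\,y)\to\nu(T,\,y).$$
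Let $t_k\geq 0$ be the generic Lelong number of $T_k$ along $E$, and put $R_k:=T_k-t_k[E]$. Then $R_k\geq-\varepsilon_k\,\omega$. Since the singularities are analytic, the local potentials of $R_k$ are not identically $-\infty$ on $E$. So $Q_k:=j^{\star}R_k+\varepsilon_k\,\eta$ is a well-defined closed positive current on $E'$, and
\begin{equation}\label{eqn:Qk}0\leq\int_{E'}Q_k\wedge\Gamma=\gamma.\{T\}-c\,t_k+O(\varepsilon_k).\end{equation}
In particular, $t_k\leq c^{-1}\,\gamma.\{T\}+O(\varepsilon_k)$. Lelong numbers do not decrease under restriction to a submanifold. Hence (\ref{eqn:mass}) and (\ref{eqn:Qk}) give
$$\nu(T_k,\,y)-t_k=\nu(R_k,\,y)\leq\nu(Q_k,\,y')\leq C_1\ \gamma.\{T\}+O(\varepsilon_k).$$
Letting $k\to+\infty$, we get $\nu(T,\,y)\leq(C_1+c^{-1})\ \gamma.\{T\}$. Proposition \ref{Prop:criterion} completes the proof. \hfill$\Box$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:normal}.} Assume $(a)$. The blow-up $\widehat X$ of $X$ along $Y$ is of class ${\cal C}$. Its exceptional divisor $E=\Proj(N)$ is Moishezon because $Y$ is, and ${\cal O}(-E)_{|E}={\cal O}_{\Proj(N)}(1)$ is not psef. (If $Y$ is a hypersurface, then $\widehat X=X$ and $E=Y$.) By Proposition \ref{Prop:divisor}, $\widehat X$ is Moishezon, hence so is $X$.

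It remains to see that $(b)$ implies $(a)$. If $N$ is ample, then so is $H:=\det N$, and $Y$ is projective. Let $\xi$ be the class of ${\cal O}_{\Proj(N)}(1)$ and let $h$ be the pullback of $c_1(H)$ to $\Proj(N)$. The class $\xi+Kh$ is ample for large $K$. Suppose that $\xi$ is psef. Then, for every $\delta\in(0,\,K)$, the class
$$\xi+\delta h=\Big(1-\frac{\delta}{K}\Big)\,\xi+\frac{\delta}{K}\,(\xi+Kh)$$
is big. Choose $\delta$ rational and so small that the $\Q$-twist $N\langle-\delta H\rangle$ is ample [Laz04, \S 6.2]. For large and divisible $m$, bigness provides a non-zero section of $S^mN^{\star}\otimes H^{m\delta}$. This is a non-zero morphism from the ample bundle $S^mN\otimes H^{-m\delta}$ to ${\cal O}_Y$. On a smooth curve in $Y$ along which it does not vanish identically, it gives a quotient line bundle of degree $\leq 0$. This contradicts ampleness, so $N^{\star}$ is not psef.

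The last assertion of the theorem holds because a K\"ahler Moishezon manifold is projective [Moi66]. \hfill$\Box$

\section{Remarks on the non-K\"ahler context}

The class ${\cal C}$ assumption cannot be removed from Theorem \ref{The:normal}. The twistor space of a K3 surface is not Moishezon, although its twistor lines have normal bundle ${\cal O}(1)\oplus{\cal O}(1)$. For twistor spaces, Theorem \ref{The:normal} recovers Campana's result [Cam91] that those of class ${\cal C}$ are Moishezon.

Nor can class ${\cal C}$ be replaced by the $\partial\bar\partial$-property in Theorem \ref{The:balanced}. Clemens threefolds with $b_2=0$ are not Moishezon. They carry balanced metrics [FLY12], whose classes are zero, hence rational, and the general ones satisfy the $\partial\bar\partial$-lemma [Fri19]. On such manifolds the algebra $\g$ is still defined, but there is no K\"ahler cone on which to run the flow.

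\vspace{4ex}

\noindent{\bf References.}

\begin{description}\itemsep0pt

\item[{[AB96]}] L. Alessandrini, G. Bassanelli --- {\it The Class of Compact Balanced Manifolds Is Invariant under Modifications} --- Lecture Notes in Pure and Appl. Math. {\bf 173}, Dekker (1996), 1--17.

\item[{[Bou02]}] S. Boucksom --- {\it On the Volume of a Line Bundle} --- Internat. J. Math. {\bf 13} (2002), 1043--1063.

\item[{[BDPP13]}] S. Boucksom, J.-P. Demailly, M. P\u{a}un, T. Peternell --- {\it The Pseudo-effective Cone of a Compact K\"ahler Manifold and Varieties of Negative Kodaira Dimension} --- J. Alg. Geom. {\bf 22} (2013), 201--248.

\item[{[Cam91]}] F. Campana --- {\it On Twistor Spaces of the Class ${\cal C}$} --- J. Diff. Geom. {\bf 33} (1991).

\item[{[Dem92]}] J.-P. Demailly --- {\it Regularization of Closed Positive Currents and Intersection Theory} --- J. Alg. Geom. {\bf 1} (1992), 361--409.

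\item[{[Dem93]}] J.-P. Demailly --- {\it A Numerical Criterion for Very Ample Line Bundles} --- J. Diff. Geom. {\bf 37} (1993), 323--374.

\item[{[DP04]}] J.-P. Demailly, M. P\u{a}un --- {\it Numerical Characterization of the K\"ahler Cone of a Compact K\"ahler Manifold} --- Ann. of Math. {\bf 159} (2004), 1247--1274.

\item[{[Fri19]}] R. Friedman --- {\it The $\partial\bar\partial$-Lemma for General Clemens Manifolds} --- Pure Appl. Math. Q. {\bf 15} (2019).

\item[{[FLY12]}] J. Fu, J. Li, S.-T. Yau --- {\it Balanced Metrics on Non-K\"ahler Calabi-Yau Threefolds} --- J. Diff. Geom. {\bf 90} (2012).

\item[{[Laz04]}] R. Lazarsfeld --- {\it Positivity in Algebraic Geometry II} --- Springer (2004).

\item[{[LX16]}] B. Lehmann, J. Xiao --- {\it Convexity and Zariski Decomposition Structure} --- Geom. Funct. Anal. {\bf 26} (2016).

\item[{[Lin20]}] H.-Y. Lin --- {\it On the Dual Positive Cones and the Algebraicity of a Compact K\"ahler Manifold} --- arXiv e-print (2020).

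\item[{[LMMQ26]}] B. Liu, X. Ma, G. Marinescu, X. Qin --- {\it Strong Transcendental Holomorphic Morse Inequality on Compact K\"ahler Manifolds} --- arXiv:2612.11167.

\item[{[Mic82]}] M. L. Michelsohn --- {\it On the Existence of Special Metrics in Complex Geometry} --- Acta Math. {\bf 149} (1982).

\item[{[Moi66]}] B. Moishezon --- {\it On $n$-Dimensional Compact Complex Varieties with $n$ Algebraically Independent Meromorphic Functions} --- Izv. Akad. Nauk SSSR Ser. Mat. {\bf 30} (1966).

\item[{[OP00]}] K. Oguiso, T. Peternell --- {\it Projectivity via the Dual K\"ahler Cone: Huybrechts' Criterion} --- Asian J. Math. {\bf 4} (2000).

\item[{[OP04]}] K. Oguiso, T. Peternell --- {\it The Dual K\"ahler Cone of Compact K\"ahler Threefolds} --- Comm. Anal. Geom. {\bf 12} (2004).

\item[{[Ott16]}] J. C. Ottem --- {\it On Subvarieties with Ample Normal Bundle} --- J. Eur. Math. Soc. {\bf 18} (2016).

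\item[{[Ou25]}] W. Ou --- {\it A Characterization of Uniruled Compact K\"ahler Manifolds} --- arXiv e-print (2025).

\item[{[Pop15]}] D. Popovici --- {\it Volume and Self-Intersection of Differences of Two Nef Classes} --- arXiv:1505.03457.

\item[{[Tom10]}] M. Toma --- {\it A Note on the Cone of Mobile Curves} --- C. R. Math. Acad. Sci. Paris {\bf 348} (2010), 71--73.

\item[{[Tos26]}] V. Tosatti --- {\it Transcendental Morse Inequality on K\"ahler Manifolds} --- arXiv:2608.30153.

\item[{[WN19]}] D. Witt Nystr\"om --- {\it Duality between the Pseudoeffective and the Movable Cone on a Projective Manifold} (with an appendix by S. Boucksom) --- J. Amer. Math. Soc. {\bf 32} (2019).

\item[{[Yau78]}] S.-T. Yau --- {\it On the Ricci Curvature of a Compact K\"ahler Manifold and the Complex Monge-Amp\`ere Equation I} --- Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\end{description}

\end{document}
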